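# Dynamical mean-field theory is exact for the Hubbard model in infinite dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive dynamical mean-field theory (DMFT) from the Fermi–Hubbard model on $\mathbb Z^d$ as $d\to\infty$. At every positive temperature, interaction and chemical potential, every limit of lattice-symmetric Gibbs states is a mixture of products of Anderson impurity states satisfying the DMFT self-consistency equation. At high temperature or weak coupling the solution is unique and the whole sequence converges. For product initial states we derive nonequilibrium DMFT on every finite time interval, with error $O(d^{-1/2})$ uniformly in the interaction.

## 1. Introduction

The Hubbard Hamiltonian on $\mathbb Z^d$, in the scaling of Metzner and Vollhardt [1], is
$$H=-\frac1{\sqrt{2d}}\sum_{\text{edges }xy}\ \sum_{\varsigma=\uparrow,\downarrow}(c^*_{x\varsigma}c_{y\varsigma}+c^*_{y\varsigma}c_{x\varsigma})+\sum_xh_x,\qquad h_x=Un_{x\uparrow}n_{x\downarrow}-\mu(n_{x\uparrow}+n_{x\downarrow}).$$
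DMFT asserts that, as $d\to\infty$, the self-energy becomes local and each site becomes an impurity in a self-consistent free-fermion bath [1–4]. The same is asserted out of equilibrium [5]. The derivations count powers of $d$ term by term, without controlling remainders. We know of no proof for any $U\neq0$.

**Best previous rigorous results.**

- Farhat, Périce and Petrat derived the large-coordination limit of the dynamics [6] and ground-state energy [7] of the Bose–Hubbard model with hopping of order $1/d$. There the neighbours act through a scalar order parameter, and no bath survives.
- Lin and Lindsey [8] proved that the self-energy of an impurity model is supported on the impurity. Cancès, Kirsch and Perrin-Roussel [9] proved existence for the DMFT equations with the impurity problem replaced by its second-order approximation. Neither result derives DMFT from the lattice model.
- For the SYK model, which has random all-to-all couplings, He [10] derived the Schwinger–Dyson free energy, and Schmidhuber and Zlokapa [11] developed a rigorous cavity method.

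**What is new.** Theorems 1 and 2 derive fermionic DMFT, with the exact impurity problem, from the lattice model at every $U$, in and out of equilibrium.

**Method.** We start from an idea of Merkli and Rafiyi [12]. If a system is coupled with strength $N^{-1/2}$ to $N$ independent partners with vanishing odd moments, only pairings survive in its Dyson series. The partners can therefore be replaced by a Gaussian reservoir. We apply this at every site, with $N=2d$ and with fermion parity removing the odd moments.

Our partners interact with each other, and Gibbs states are not product states. We overcome this with commutator bounds that are uniform in $d$ and independent of the state.

## 2. Results

Commutators $[X,Y]$ and tensor products are graded. We write $\{X,Y\}$ when both operators are odd.

Put $c_{x\uparrow}=(\gamma_{x1}+i\gamma_{x2})/\sqrt2$ and $c_{x\downarrow}=(\gamma_{x3}+i\gamma_{x4})/\sqrt2$. The $\gamma_{xa}$ are self-adjoint, satisfy $\{\gamma_{xa},\gamma_{yc}\}=\delta_{xy}\delta_{ac}$, and generate the on-site algebra $\mathfrak A_x$. With $\sigma_2$ the second Pauli matrix, let
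$$\varepsilon=(2d)^{-1/2},\qquad J_{xy}=\varepsilon\,1_{|x-y|=1},\qquad \sigma=\sigma_2\oplus\sigma_2,\qquad T_{xy}=J_{xy}\sigma .$$
Then $H=\sum_xh_x+\sum_{\text{edges}}\gamma_x^{\mathsf T}T_{xy}\gamma_y$. The hopping terms touching $x$ add up to
$$V_x=i\gamma_x^{\mathsf T}b_x,\qquad b_x=-i\sum_yT_{xy}\gamma_y,\qquad b_{xa}=b_{xa}^*,\quad b_{xa}^2=\tfrac12. \tag{2.1}$$
Let $\rho$ be the standard Gaussian measure, and let $\mathbb L=\bigcup_n\mathbb Z^n$.

### Equilibrium

A *bath* is a continuous, real, positive-definite $4\times4$ matrix function $D(t)$ with $D(0)=1$. Its *impurity model* is generated by four Majorana operators $\gamma_a$ and by self-adjoint fields $b_a(t)$ anticommuting with them, where
$$\{b_a(t),b_c(s)\}=D_{ac}(t-s).$$
The free dynamics evolves $\gamma$ by $h$ and shifts the time argument of $b$. The full dynamics is its perturbation by $V=i\gamma^{\mathsf T}b(0)$.

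This is the Anderson impurity model, allowing magnetic and superconducting baths. It has a unique even $\beta$-KMS state $\varphi_D$ (Lemma 4). For $\operatorname{Im}z>0$ define the hybridization, Green function and self-energy by
$$\Delta(z)=-i\int_0^\infty e^{izt}D(t)\,dt,\qquad G(z)=-i\int_0^\infty e^{izt}\varphi_D(\{\gamma(t),\gamma^{\mathsf T}\})\,dt,$$
$$\Sigma(z)=z-\Delta(z)-G(z)^{-1}.$$
The chemical potential is included in $\Sigma$.

**Theorem 1.** Fix $\beta\in(0,\infty)$ and $U,\mu\in\mathbb R$. Let $\omega_d$ be an even $\beta$-KMS state on $\mathbb Z^d$, invariant under translations and coordinate permutations. (Any thermodynamic limit of periodic Gibbs states qualifies.) Every sequence $d\to\infty$ has a subsequence, and a random family of baths $(D_x)_{x\in\mathbb L}$ with translation-invariant law, for which the following hold.

**(a) Impurity limit.** For all $x_j\in\mathbb L$, $A_j\in\mathfrak A_{x_j}$ and $t_j\in\mathbb R$,
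$$\omega_d\big(A_1(t_1)\cdots A_m(t_m)\big)\longrightarrow\mathbb E\Big[\big({\textstyle\bigotimes_x}\varphi_{D_x}\big)\big(A_1(t_1)\cdots A_m(t_m)\big)\Big].$$
On the right, each site evolves in its own impurity model.

**(b) Self-consistency.** Let $T^{(n)}$ be the hopping matrix of $\mathbb Z^n$, with amplitude $(2n)^{-1/2}$. For every $x\in\mathbb L$ and $\operatorname{Im}z>0$,
$$G_x(z)=\lim_{n\to\infty}\Big[\big(z-T^{(n)}-{\textstyle\bigoplus_{y\in\mathbb Z^n}}\Sigma_y(z)\big)^{-1}\Big]_{xx}\quad\text{in }L^1(\mathbb P). \tag{2.2}$$
On the event that $D_x$ does not depend on $x$, this is the standard DMFT equation
$$G(z)=\int\big(z-\xi\sigma-\Sigma(z)\big)^{-1}\rho(d\xi). \tag{2.3}$$

**(c) Uniqueness.** There are positive constants $\beta_0(U,\mu)$ and $U_0(\beta,\mu)$ such that, if $\beta<\beta_0$ or $|U|<U_0$, exactly one bath $D$ solves (2.3). In that case (a) holds along the full sequence, with $D_x=D$. Moreover, with $\xi_k=2\varepsilon\sum_i\cos k_i$, the retarded lattice Green function satisfies
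$$\int_{[-\pi,\pi]^d}\big\|\widehat G^d(k,z)-(z-\xi_k\sigma-\Sigma(z))^{-1}\big\|^2\frac{dk}{(2\pi)^d}\longrightarrow0. \tag{2.4}$$

Equation (2.2) is the site-dependent form of DMFT. Randomness and site dependence allow for ordered phases, such as the expected Néel phase. We do not determine which solutions are selected outside regime (c), and we do not treat $\beta=\infty$.

### Dynamics

Fix $\tau>0$, and let $p\in\{0,1\}$ label the two sublattices. Let the on-site terms $h_p(t)$ be arbitrary continuous, even, self-adjoint operators. Let $\omega$ be the product of arbitrary even one-site states $\omega_p$. This includes the Néel state.

A *nonequilibrium bath* is a continuous positive semidefinite kernel $\Gamma_{ac}(t,s)=\langle f_a(t),f_c(s)\rangle$ on $[0,\tau]^2$. Realize it by fermion fields $b_a(t)=a(f_a(t))+a^*(f_a(t))$ in the Fock vacuum. The impurity of type $p$ starts in $\omega_p$ and has Hamiltonian $h_p(t)+i\gamma^{\mathsf T}b(t)$.

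On the Keldysh contour $0\to\tau\to0$, with ordering $\mathcal T$, put
$$\Delta_p=-i\langle\mathcal T\,b\,b^{\mathsf T}\rangle,\qquad G_p=-i\langle\mathcal T\gamma\gamma^{\mathsf T}\rangle,\qquad Z_p=G_p(1+\Delta_pG_p)^{-1}.$$
Products are contour convolutions (see Section 4), and $Z_p$ is the kernel usually written $(i\partial_t-\Sigma_p)^{-1}$. The DMFT equations are
$$(1+M_pZ_p)\Delta_p=M_p,\qquad M_p=\sum_{k\ge1}(2k-1)!!\,(\sigma Z_{1-p}\sigma Z_p)^{k-1}\sigma Z_{1-p}\sigma. \tag{2.5}$$
This is the Volterra form of the self-consistency condition. It gives $G_p=Z_p+Z_pM_pZ_p$. For equal sublattices this reads $G=\int(1-\xi Z\sigma)^{-1}Z\,\rho(d\xi)$.

**Theorem 2.** For every $\tau$, exactly one pair of nonequilibrium baths solves (2.5). For $A_j\in\mathfrak A_{x_j}$ with $\|A_j\|\le1$, and $t_j\in[0,\tau]$ in any order,
$$\Big|\omega\big(A_1(t_1)\cdots A_m(t_m)\big)-\big\langle A_1(t_1)\cdots A_m(t_m)\big\rangle_{\rm DMFT}\Big|\le \frac{C(\tau,m)}{\sqrt d}. \tag{2.6}$$
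Here $\langle\cdot\rangle_{\rm DMFT}$ refers to the product of the impurity models.

Let $G^d_{xy}=-i\omega(\mathcal T\gamma_x\gamma_y^{\mathsf T})$, and let $\mathcal G=Z+ZT\mathcal G$ be the lattice Green function with the local DMFT self-energy. Then, in the supremum norm on the contour,
$$\sum_y\|G^d_{xy}-\mathcal G_{xy}\|^2\le C(\tau)/d. \tag{2.7}$$
The constants do not depend on $h_p$ or $\omega_p$.

## 3. Commutator bounds uniform in the dimension

Let $E(s)=e^{sJ}$. Its entries are nonnegative and increasing in $s$, and $JE(s)\le E(s+1)$ entrywise. It factorizes over coordinates into Bessel functions
$$I_k(2\varepsilon s)\le(\varepsilon s)^ke^{\varepsilon^2s^2}/k!.$$
Together with $E_{xy}\le E_{xx}$, this gives
$$1\le E_{xx}(s)\le e^{s^2/2},\qquad E_{xy}(s)\le\varepsilon s\,e^{s^2/2}\quad(x\ne y).$$

**Convention.** Times are bounded by a fixed $\tau$. The notations $X\lesssim Y$ and $X=O(Y)$ mean $\|X\|\le CY$, where each $E$ in $Y$ stands for $E(C)$. The constant is independent of $d$, the volume, the sites and the on-site terms. Thus
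$$EE\lesssim E,\qquad JE\lesssim E,\qquad \sum_yE_{xy}^2\lesssim1,\qquad E_{xy}\lesssim\varepsilon\quad(x\ne y). \tag{3.1}$$
We prove lattice estimates on finite $\Lambda\subset\mathbb Z^d$. They pass to $\mathbb Z^d$ because the finite-volume dynamics converge in norm.

Allow each site finitely many extra fermion modes that do not hop. Call a piecewise continuous Hamiltonian *admissible* if it has the form
$$\sum_xh_x(t)+\sum_{\text{edges}}\lambda_{xy}(t)\,\gamma_x^{\mathsf T}T_{xy}\gamma_y,\qquad\lambda_{xy}(t)\in[-1,1],$$
with arbitrary even self-adjoint on-site terms.

An *evolved operator at $x$* of age $t$ is an operator $\mathcal U^*A\,\mathcal U$. Here $A\in\mathfrak A_x$ is even or odd, $\|A\|\le1$, and $\mathcal U$ is an admissible propagator over an interval of length $t$. Admissible propagators are closed under products and inverses. They include all products of even on-site unitaries, with age $1$.

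Given $x$, let a superscript $0$ denote the *cavity evolution*, in which the hopping at $x$ is deleted. Then
$$X(t)=W(t)^*X^0(t)W(t),\qquad i\dot W=V(t)W,\qquad V(t)=i\gamma_x^0(t)^{\mathsf T}b_x^0(t). \tag{3.2}$$
Here $\gamma^0_x(t)\in\mathfrak A_x$, while the *cavity field* $b^0_x(t)$ lives on $\Lambda\setminus\{x\}$. As in (2.1), $\|V(t)\|\le2$. Hence the Dyson series for $W$ converges for all times, uniformly in $d$.

**Lemma 1.** If $X,Y,Z$ are evolved operators at $x,y,z$ of bounded age, then
$$\|[Y,X]\|\lesssim E_{xy},\qquad\|[Z,[Y,X]]\|\lesssim\Theta_{xyz}:=\sum_{u\in\Lambda}E_{xu}E_{yu}E_{zu}.$$

These are Lieb–Robinson bounds of path-sum type [13] and multi-commutator type [14].

*Proof.* After conjugating all the operators, we may assume $Y\in\mathfrak A_y$. Put $\delta=[Y,\cdot]$ and $\delta'=[Z,\cdot]$. Let $f_x(t)$ and $g_x(t)$ be the suprema of $\|\delta X\|$ and $\|\delta'\delta X\|$ over evolved operators at $x$ of age at most $t$.

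By (3.2), $X=W^*A'W$ with $A'\in\mathfrak A_x$. Each component of $b_x^0(s)$ is a combination of evolved operators of age $s$ at the sites $v$, with coefficients bounded by $J_{xv}$. If $x\neq y$, then $\delta$ annihilates $\mathfrak A_x$. Duhamel's formula therefore gives
$$f_x(t)\le2\delta_{xy}+C\int_0^t(Jf(s))_x\,ds.$$
Iteration yields $f_x(t)\le2E_{xy}(Ct)$.

Next expand $W^*A'W$ in its Dyson series and apply the Leibniz rule. Every factor $F$, whether on-site or a cavity field, satisfies $\|\delta F\|\lesssim E_{xy}$ and $\|\delta'F\|\lesssim E_{xz}$. For an on-site factor, $\delta F$ lies in $\mathfrak A_x$ and vanishes unless $x=y$. So $\|\delta'\delta F\|\lesssim E_{xy}E_{xz}$ for such factors.

The only remaining terms are those in which both derivations hit the same cavity field. Summing the series,
$$g_x(t)\le CE_{xy}E_{xz}+C\int_0^t(Jg(s))_x\,ds.$$
Iteration proves the second bound. ∎

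Since $JE\lesssim E$, the lemma remains true when an evolved operator at $x$ is replaced by a cavity field $b^0_{xa}(t)$. If all three operators belong to the cavity system, we apply the lemma on $\Lambda\setminus\{x\}$. The term $u=x$ is then absent from $\Theta$, and (3.1) gives the central estimate
$$\Theta_{xxy}\le\sum_{u\ne x}E_{xu}^2E_{uy}\lesssim\varepsilon E_{xy}\qquad\text{for all }y,\text{ including }y=x. \tag{3.3}$$

## 4. From a cavity recursion to self-consistency

We use two algebras of continuous $4\times4$ matrix kernels.

- *Retarded kernels* $K(t,s)$ are defined for $0\le s\le t\le\tau$ and have scalar or operator entries. Their product is $(KL)(t,s)=\int_s^tK(t,u)L(u,s)\,du$.
- *Contour kernels* are pairs $K^>,K^<$ on $[0,\tau]^2$, giving the values when the first argument is later or earlier on the contour. Convolution is $(KL)^\gtrless=K^RL^\gtrless+K^\gtrless L^A$, where $K^R=1_{t>s}(K^>-K^<)$ and $K^A=-1_{t<s}(K^>-K^<)$.

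Let $\|K\|_t$ be the supremum norm over times at most $t$, and put $\|K\|=\|K\|_\tau$. Integration over ordered times gives, in both algebras,
$$\|K_0\cdots K_k\|_t\le\frac{(4t)^k}{k!}\prod_j\|K_j\|_t,\qquad\|KML\|_t\lesssim\|K\|_t\|L\|_t\int_0^t\|M\|_s\,ds. \tag{4.1}$$
In particular, $1+K$ is always invertible.

For a bounded family of kernels $F=(F_x)$, give a walk $x_0,\dots,x_k$ the weight $F_{x_0}T_{x_0x_1}F_{x_1}\cdots F_{x_k}$. Let $\mathcal G^S_{xy}[F]$ be the sum over all walks from $x$ to $y$ avoiding a set $S$. Let $\mathcal P^S_{xy}[F]$ be the sum over the self-avoiding ones. We omit $S$ when it is empty. Define
$$\mathcal B_x[F]=\sum_{v,w}T_{xv}\,\mathcal G^{\{x\}}_{vw}[F]\,T_{wx},\qquad\mathcal L_x[F]=\sum_{v,w}T_{xv}\,\mathcal P^{\{x\}}_{vw}[F]\,T_{wx}.$$

By (4.1), $\mathcal G^S_{xy}$ and $\mathcal P^S_{xy}$ are $O(E_{xy})$. Replacing one factor at a time shows that, on bounded sets,
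$$\mathbb E\|\mathcal P^S_{xy}[F]-\mathcal P^S_{xy}[F']\|_t\lesssim E_{xy}\sup_u\mathbb E\|F_u-F'_u\|_t. \tag{4.2}$$
The expectations allow for random families. The same bound holds for $\mathcal L_x$, with $E_{xy}$ replaced by $1$.

The next lemma is an approximate form of Feenberg's expansion [15].

**Lemma 2.** Suppose kernels $F^S_{xy}$, defined for finite $S$ and $x,y\notin S$, satisfy the following uniformly in $S$:

1. $F^S_{xy}=O(E_{xy})$.
2. $F^S_{xy}=\sum_{v\notin S\cup\{x\}}F^S_{xx}T_{xv}F^{S\cup\{x\}}_{vy}+O(\varepsilon E_{xy})$ for $x\ne y$.
3. $F^{S\cup\{w\}}_{xx}=F^S_{xx}+O(\varepsilon)$ for $w\neq x$.

Put $F_x=F^\emptyset_{xx}$. Then
$$F^\emptyset_{xy}=\mathcal P_{xy}[F]+O(\varepsilon E_{xy}),\qquad\sum_{v,w}T_{xv}F^{\{x\}}_{vw}T_{wx}=\mathcal L_x[F]+O(\varepsilon).$$

*Proof.* Iterate hypothesis 2, stopping each path when it reaches $y$. By (4.1), the errors total at most
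$$\sum_k\frac{C^{k+1}}{k!}\,\varepsilon\,(J^kE)_{xy}\lesssim\varepsilon E_{xy}.$$
The paths unfinished after $k$ steps contribute at most $C^{k+1}(J^kE)_{xy}/k!$, which tends to zero.

In a finished path of length $k$, hypothesis 3 replaces each diagonal factor by $F_{x_j}$ at cost $O((|S|+k)\varepsilon)$. Summing again,
$$F^S_{xy}=\mathcal P^S_{xy}[F]+O\big((1+|S|)\varepsilon E_{xy}\big).$$
Use this with $|S|=0$ and $|S|=1$. ∎

**Lemma 3.** Let $(G_x)$ and $(\Delta_x)$ be possibly random families of kernels with scalar entries, bounded by a deterministic constant. Put
$$Z_x=G_x(1+\Delta_xG_x)^{-1},\qquad\eta=\sup_x\mathbb E\|\Delta_x-\mathcal L_x[G]\|.$$
Then
$$\mathbb E\|\mathcal B_x[Z]-\Delta_x\|\lesssim\varepsilon+\eta,\qquad\mathbb E\|\mathcal G_{xy}[Z]-\mathcal P_{xy}[G]\|\lesssim(\varepsilon+\eta)E_{xy}.$$

*Proof.* The kernels $\mathcal G^S_{xy}[Z]$ satisfy the hypotheses of Lemma 2. Hypothesis 2 holds exactly, by cutting a walk at its last visit to $x$. Hypothesis 3 holds because the closed walks from $x$ that visit $w$ have total weight $O(E_{xw}^2)$. Thus, with $g_x=\mathcal G_{xx}[Z]$,
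$$\mathcal B_x[Z]=\mathcal L_x[g]+O(\varepsilon).$$

Cutting at the first return gives $g_x=Z_x+Z_x\mathcal B_xg_x$. By definition, $G_x=Z_x+Z_x\Delta_xG_x$. Hence
$$g_x-G_x=g_x(\mathcal B_x-\Delta_x)G_x.$$
Let $e(t)=\sup_x\mathbb E\|\mathcal B_x-\Delta_x\|_t$. By (4.1) and (4.2),
$$e(t)\lesssim\varepsilon+\eta+\int_0^te(s)\,ds.$$
Gronwall's inequality gives the first claim, and also $\mathbb E\|g_x-G_x\|\lesssim\varepsilon+\eta$. Lemma 2 and (4.2) then give the second claim. ∎

## 5. Proof of Theorem 1

We use three standard facts.

**(F1)** For a strongly continuous dynamics $\alpha$ on a unital C\*-algebra, the KMS states are invariant and form a weak\* compact convex set. They are characterized by
$$\int f(t)\,\omega(A\alpha_tB)\,dt=\int f(t+i\beta)\,\omega(\alpha_t(B)A)\,dt$$
for all $A,B$ and all $\hat f\in C_c^\infty$ [16, §5.3].

**(F2)** Perturbing the dynamics by a self-adjoint element of the algebra induces a bijection of KMS states, given by the normalized imaginary-time Dyson series [16, §5.4.1]. For an even perturbation, the bijection and its inverse therefore preserve evenness.

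**(F3)** A quasi-free dynamics on a Clifford algebra has an even quasi-free KMS state [17].

### 5.1 The impurity model

**Lemma 4.** A finite tensor product of impurity models has exactly one even KMS state, namely $\bigotimes\varphi_{D_x}$. For a single impurity,
$$\Sigma(z)=\Sigma_\infty+q^*(z-L_2)^{-1}q, \tag{5.1}$$
where $\Sigma_\infty$ and $L_2$ are self-adjoint and $\|\Sigma_\infty\|+\|q\|\le C\|h\|$. If $U=0$, then $\Sigma$ does not depend on the bath.

*Proof.* Write the free bath dynamics as $b(f)\mapsto b(e^{it\ell}f)$, with $b$ complex-linear. Let $\varphi$ be an even KMS state of the free dynamics. For an odd monomial $F$ and a vector $f$ of compact spectral support, the KMS condition gives Gaudin's identity [18]:
$$\varphi\big(F\,b((1+e^{-\beta\ell})f)\big)=\varphi(\{F,b(f)\}).$$
The right side has lower degree in the bath fields. So $\varphi$ is determined by its restriction to the impurity sites, which must be their Gibbs state.

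Existence follows from (F3), and (F2) transfers existence and uniqueness to the full dynamics. A product of even KMS states is KMS, so the unique state is the product.

For (5.1), complete the odd operators in the inner product $\langle X,Y\rangle=\varphi_D(\{X^*,Y\})$. The dynamics acts on this space as a unitary group $e^{itL}$. Decompose the space as $\mathfrak K_0\oplus\mathfrak K_1\oplus\mathfrak K_2$, where $\mathfrak K_0$ is spanned by the orthonormal vectors $\gamma_a$, and $\mathfrak K_1$ by the bath fields. Then
$$L\gamma_a=[h,\gamma_a]-ib_a(0),\qquad[h,\gamma_a]\perp\mathfrak K_1,\qquad Lb(f)\in b(\ell f)+\mathfrak K_0\quad(f\in\operatorname{dom}\ell).$$
The compression of $L$ to $\mathfrak K_0^\perp$ is therefore $\ell\oplus L_2$, with $L_2$ self-adjoint.

Since $G(z)$ is the $\mathfrak K_0$ block of $(z-L)^{-1}$, the Schur complement formula gives (5.1). Here $\Sigma_\infty$ and $q$ are the $\mathfrak K_0$ and $\mathfrak K_2$ components of $\gamma\mapsto[h,\gamma]$. If $U=0$, this map is a fixed linear map of $\mathfrak K_0$. ∎

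Attach to each site its space $\mathfrak K_2$. By (5.1), on any subset of $\mathbb Z^n$, the operator $(z-T^{(n)}-\bigoplus_y\Sigma_y(z))^{-1}$ is then a compression of the resolvent of a self-adjoint operator. In particular, its norm is at most $1/\operatorname{Im}z$.

### 5.2 Part (a)

Work in the C\*-algebra of bounded sequences $(X_d)$ of lattice observables, modulo sequences that tend to zero in norm. Let $\mathfrak J_x$ be generated by $\mathfrak A_x$ and the cavity fields $b^0_x(t)$, $t\in\mathbb R$. Let $\mathfrak M$ be generated by all the $\mathfrak J_x$, $x\in\mathbb L$.

**Dynamics.** Uniformly in $d$,
$$\|[H,\gamma_{xa}]\|+\|[H-V_x,b_{xa}]\|\le C(1+\|h\|). \tag{5.2}$$
The first term is bounded by (2.1). The on-site part of the second term is, up to a phase, $\sum_vJ_{xv}\,i[h_v,\gamma_{va'}]$ for some $a'$. Its summands are self-adjoint and anticommute, so its square is at most $2\|h\|^2$. The hopping part is linear in the $\gamma$'s, with squared norm at most $(J^4)_{xx}\le3$.

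Thus $t\mapsto b_x^0(t)$ is norm continuous in the sequence algebra, and $W(t)\in\mathfrak J_x$. By (3.2), the lattice dynamics preserves each $\mathfrak J_x$ and acts strongly continuously on the separable algebra $\mathfrak M$. Along a subsequence, $\omega_d$ converges to an even state $\omega$ on $\mathfrak M$. By (F1) and dominated convergence, $\omega$ is KMS.

**Central elements.** For $x\ne y$, Lemma 1 and (3.1) show that $\mathfrak J_x$ and $\mathfrak J_y$ commute in the graded sense. Consider the even elements
$$\widehat D_x(t,s)=\{b_x^0(t),b_x^0(s)^{\mathsf T}\}.$$
They commute with $\mathfrak A_x$, and by (3.3) they commute with every $b_x^0(u)$. Hence they are central in $\mathfrak M$. By (3.2) and centrality, the full dynamics maps $\widehat D_x(t,s)$ to $\widehat D_x(t+u,s+u)$.

**Decomposition.** We decompose $\omega$ into extremal states, as is customary for static mean-field models [19]. By Choquet's theorem, $\omega=\int\varphi\,\mathbb P(d\varphi)$, with $\mathbb P$ carried by the extreme points of the set of even KMS states.

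Fix such a $\varphi$. If $c$ is even and central with $0\le c\le1$, then $\varphi(c\,\cdot)$ and $\varphi((1-c)\,\cdot)$ are positive even KMS functionals. By extremality, $c$ is a scalar in the GNS representation of $\varphi$.

So in this representation $\widehat D_x(t,s)$ is a matrix of scalars. By invariance of $\varphi$, it has the form $D_x(t-s)$. The function $D_x$ is real, continuous and positive-definite, with $D_x(0)=1$. It is therefore a bath.

The generators of $\mathfrak J_x$ now satisfy the defining relations of the impurity model with bath $D_x$, and (3.2) is its dynamics. So any finite product of these impurity models maps homomorphically into the representation, intertwining the dynamics. The pullback of $\varphi$ is an even KMS state, and by Lemma 4 it equals $\bigotimes\varphi_{D_x}$. Integrating over $\varphi$ proves (a).

The joint moments of the $D_x$ are limits of $\omega_d$-expectations. Hence their law is translation invariant.

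### 5.3 Part (b)

**Step 1: an operator recursion.** For the dynamics with $S$ removed, define the operator-valued retarded kernels
$$R^S_{xy}(t,s)=-i\{\gamma_x(t),\gamma_y(s)^{\mathsf T}\}.$$
We check the hypotheses of Lemma 2. Hypothesis 1 is Lemma 1. By (3.2) with the cavity at $w$, removing $w$ changes $\gamma_x(t)$ by
$$\|[W(t),\gamma_x^0(t)]\|\lesssim E_{xw}\lesssim\varepsilon. \tag{5.3}$$
This gives hypothesis 3.

For hypothesis 2, take the cavity at $x\neq y$. Put $Y=\gamma^0_{yc}(s)$ and $Q(u)=\{ib_x^0(u),Y\}$. Then $[V(u),Y]=\gamma^0_x(u)^{\mathsf T}Q(u)$. Differentiating $W(u)^*YW(u)$ gives
$$\gamma_{yc}(s)=W(t)^*YW(t)-i\int_s^t\gamma_x(u)^{\mathsf T}\,W(u)^*Q(u)W(u)\,du.$$
The first term anticommutes with $\gamma_x(t)$.

The operator $Q(u)$ commutes with $\mathfrak A_x$. By (3.3), its commutators with the cavity fields are $O(\varepsilon E_{xy})$. Hence so are its commutators with $W$ and with $\gamma_x(t)$. Therefore
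$$\{\gamma_x(t),\gamma_{yc}(s)\}=-i\int_s^t\{\gamma_x(t),\gamma_x(u)^{\mathsf T}\}\,Q(u)\,du+O(\varepsilon E_{xy}).$$
This is hypothesis 2, because $-iQ(u)$ is the $c$-th column of $\sum_vT_{xv}R^{S\cup\{x\}}_{vy}(u,s)$.

Writing $R_x=R_{xx}$, Lemma 2 gives, in operator norm,
$$R_{xy}=\mathcal P_{xy}[R]+O(\varepsilon E_{xy}),\qquad-i\widehat D_x=\mathcal L_x[R]+O(\varepsilon). \tag{5.4}$$

**Step 2: sampling directions.** For $n\le d$, let $\mathcal L^{(n)}_0[R]$ be the loop sum over $\mathbb Z^n\subset\mathbb Z^d$ with hopping $T^{(n)}$. It is still built from the $d$-dimensional kernels $R_x$. Fix $t$, and let $X_{n,d}$ be a matrix entry of $(\mathcal L_0^{(d)}[R]-\mathcal L_0^{(n)}[R])(t,0)$. We claim that
$$\lim_{n\to\infty}\ \sup_{d\ge n}\ \omega_d(X_{n,d}^*X_{n,d})=0. \tag{5.5}$$

There are at most $(2k-1)!!\,(2n)^k$ closed walks of length $2k$ from $0$ in $\mathbb Z^n$, since their steps can be matched in opposite pairs. By (4.1), loops of that length contribute at most $C^k(2k-1)!!/(2k-2)!$. This is summable, so it suffices to treat each fixed $k$.

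A loop of length $2k$ uses at most $k$ coordinate directions. Those using fewer contribute $O_k(1/n)$. For a set $I$ of $k$ directions, let $Y_I$ be the sum of the weights of the loops using exactly $I$, with the scalar hopping amplitudes omitted. Let $\overline Y_n$ be the average of $Y_I$ over $I\subset\{1,\dots,n\}$. The length-$2k$ contribution to $\mathcal L_0^{(n)}[R]$ is then
$$(2^kk!)^{-1}\,\overline Y_n+O_k(1/n).$$

By permutation invariance, $\omega_d(Y_I^*Y_{I'})$ has the same value for all disjoint $I,I'$. Two independent uniform $k$-sets, each drawn from $\{1,\dots,n\}$ or $\{1,\dots,d\}$, intersect with probability at most $k^2/n$. Expanding the square gives
$$\omega_d\big(|\overline Y_d-\overline Y_n|^2\big)=O_k(1/n).$$
This proves (5.5).

**Step 3: the limit.** For fixed $n$, the entries of $\mathcal L_0^{(n)}[R]$ define elements of $\mathfrak M$. A loop visits distinct sites, and each extremal $\varphi$ is a product state. Hence
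$$\varphi(\mathcal L_0^{(n)}[R])=\mathcal L_0^{(n)}[G],\qquad G_x=\varphi(R_x).$$
Here $G_x$ is the retarded impurity Green function in the time domain.

Put $\Delta_x=-iD_x$ in the time domain. Combine (5.4), (5.5) and the inequality $\mathbb E|\varphi(X)|^2\le\omega(X^*X)$. This gives $\mathcal L_0^{(n)}[G](t)\to\Delta_0(t)$ in $L^2(\mathbb P)$.

These kernels depend only on time differences. By (5.2) and (4.1), they have a common deterministic Lipschitz constant on $[0,\tau]$. With translation invariance, this gives
$$\eta_n:=\sup_{x\in\mathbb Z^n}\mathbb E\|\Delta_x-\mathcal L_x^{(n)}[G]\|\longrightarrow0. \tag{5.6}$$
Lemma 3, applied on $\mathbb Z^n$, now gives $\mathbb E\|\mathcal B^{(n)}_x[Z]-\Delta_x\|\to0$ for every $\tau$.

For large $\operatorname{Im}z$, the Laplace transform of $Z_y$ is $(z-\Sigma_y(z))^{-1}$. So the transform of $\mathcal B_x^{(n)}[Z]$ is
$$\mathcal B_x^{(n)}(z)=T^{(n)}_{x\,\cdot}\Big(\big(z-T^{(n)}-{\textstyle\bigoplus_y}\Sigma_y(z)\big)\big|_{\mathbb Z^n\setminus\{x\}}\Big)^{-1}T^{(n)}_{\cdot\,x}. \tag{5.7}$$
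The map $T^{(n)}_{\cdot\,x}$ is an isometry, so (5.7) is a compression of a self-adjoint resolvent. Its time-domain kernel is therefore bounded by $1$ for all times. Dominated convergence gives
$$\mathcal B^{(n)}_x(z)\to\Delta_x(z)\quad\text{in }L^1(\mathbb P),\qquad\operatorname{Im}z>0. \tag{5.8}$$

By the Schur formula, the diagonal block in (2.2) equals $(z-\Sigma_x-\mathcal B_x^{(n)})^{-1}$, while $G_x=(z-\Sigma_x-\Delta_x)^{-1}$. Both have norm at most $1/\operatorname{Im}z$, so (2.2) follows.

Finally, the spectral measure of $J^{(n)}$ at a site is the law of $(2n)^{-1/2}\sum_i2\cos k_i$ with independent uniform $k_i$. It converges to $\rho$, which gives (2.3).

### 5.4 Part (c)

Let $\zeta$ range over the Matsubara frequencies $i(2k+1)\pi/\beta$, $k\geq0$. For two baths, put
$$\delta=\sup_\zeta|\zeta|\,\|\Delta(\zeta)-\Delta'(\zeta)\|\le2.$$
We show that, in either regime of (c),
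$$\|\Sigma(\zeta)-\Sigma'(\zeta)\|\le\tfrac12|\zeta|\,\delta. \tag{5.9}$$
In the proof of (5.9), constants depend only on upper bounds for $\beta$ and $\|h\|$.

**High temperature.** The imaginary-time bath propagator is bounded by $1$, and its Fourier coefficients are $\Delta(\zeta)$ and $\Delta(\zeta)^*$. By Parseval, the two propagators differ by at most $C\beta\delta$ in $L^1(0,\beta)$.

By (F2),
$$G(\zeta)=\mathcal Z^{-1}\widehat N(\zeta),\qquad\widehat N(\zeta)=\int_0^\beta e^{\zeta u}N(u)\,du,$$
where
$$N(u)=-\sum_n\frac{(-1)^n}{n!}\int_{[0,\beta]^n}\big\langle\mathcal T\,V(u_1)\cdots V(u_n)\gamma(u)\gamma(0)^{\mathsf T}\big\rangle_{\rm free}\,du_1\cdots du_n.$$
The normalization $\mathcal Z\ge e^{-2\beta}$ is the same series without $-\gamma(u)\gamma(0)^{\mathsf T}$.

Each integrand is a sum of on-site correlations multiplied by Pfaffians of the bath propagator. A Pfaffian has $(n-1)!!$ terms. An on-site correlation has supremum and total variation in $u$ at most $C^{n+1}$. Its Fourier coefficient is therefore at most $C^{n+1}/|\zeta|$.

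Replace one bath propagator at a time and integrate over its two time arguments. This gives
$$|\zeta|\,\|\widehat N\|\le C,\qquad|\mathcal Z-\mathcal Z'|+|\zeta|\,\|\widehat N-\widehat N'\|\le C\beta^2\delta.$$
Thus $\|G(\zeta)-G'(\zeta)\|\le C\beta^2\delta/|\zeta|$. By (5.1), $\|G(\zeta)^{-1}\|\le C|\zeta|$. Since
$$\Sigma-\Sigma'=-(\Delta-\Delta')+G^{-1}(G-G')G'^{-1},$$
we obtain
$$\|\Sigma(\zeta)-\Sigma'(\zeta)\|\le C\beta^2|\zeta|\,\delta. \tag{5.10}$$
This proves (5.9) for small $\beta$.

**Weak coupling.** Fix $\beta$ and $\mu$. The series for $\mathcal Z$ and $\zeta\widehat N$ are holomorphic in $U$ near $0$ and obey the same upper bounds there. By Cauchy's estimate, they differ from their values at $U=0$ by at most $C|U|$, uniformly in $\zeta$ and the bath.

On a smaller complex disc we therefore still have $|\mathcal Z|^{-1}\le C$ and $\|G^{-1}\|\le C|\zeta|$. So (5.10) holds on that disc. By Lemma 4, $\Sigma-\Sigma'$ vanishes at $U=0$. The Schwarz lemma gives (5.9) for small $|U|$.

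**Uniqueness.** Consider two families of baths, each satisfying $\mathcal B_x^{(n)}(\zeta)\to\Delta_x(\zeta)$ for all $x$ and $\zeta$ along a common sequence of $n$. The resolvent identity in (5.7) gives
$$\|\mathcal B^{(n)}_x(\zeta)-\mathcal B'^{(n)}_x(\zeta)\|\le|\zeta|^{-2}\sup_y\|\Sigma_y(\zeta)-\Sigma'_y(\zeta)\|.$$
By (5.9), $\sup_x\delta_x\le\frac12\sup_x\delta_x$, so every $\delta_x$ vanishes. A bounded holomorphic function on $\operatorname{Im}z>1$ that vanishes at the Matsubara frequencies there is zero, by the Blaschke condition. So the two families coincide.

By (5.8), almost all realizations in (b) have this convergence along one subsequence of $n$. Hence $(D_x)$ is deterministic. By translation invariance it is constant in $x$, and so it solves (2.3).

Conversely, by the Schur formula, any solution of (2.3) gives a constant family with this convergence along all $n$. This proves uniqueness, and hence convergence along the full sequence of dimensions.

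**The lattice Green function.** Let $G^d_{0y}=\omega_d(R_{0y})$ and fix $t$. Up to coordinate permutations, there are finitely many self-avoiding paths of length $k$ from $0$. For each one, (a) gives
$$\omega_d(R_{x_0}\sigma\cdots\sigma R_{x_k})(t,0)\to(G\sigma\cdots\sigma G)(t).$$
The paths of length $k$ therefore contribute to $\omega_d(\mathcal P_{0y}[R])-\mathcal P_{0y}[G]$ an $\ell^2_y$-norm of at most
$$\kappa_{k,d}\,\frac{C^{k+1}}{k!}\sqrt{(2k-1)!!},$$
where $\kappa_{k,d}\le1$ and $\kappa_{k,d}\to0$ as $d\to\infty$. The sum over $k$ tends to zero.

By (5.4), (5.6) and Lemma 3, it follows that $G^d_{0y}(t)-\mathcal G_{0y}[Z](t)\to0$ in $\ell^2_y$. Both kernels are compressions of unitaries, so their $\ell^2_y$-norms are bounded uniformly in $t$. Taking Laplace transforms and applying Plancherel's theorem proves (2.4). ∎

## 6. Proof of Theorem 2

### 6.1 Only pairings survive

We use the resampling technique of Chatterjee [20]. Add a second, non-hopping copy of each site, and let $\hat\omega=\omega\otimes\omega$. Let $r_w$ swap the two copies at $w$. It preserves $\hat\omega$. It acts on the Majorana operators with determinant $1$, so it is implemented by an even on-site unitary $u_w$.

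Order the sites, and put
$$\nabla_w=\mathrm{id}-r_w,\qquad X_w=\nabla_w\Big(\prod_{v<w}r_v\Big)X.$$
Then $r_wX_w=-X_w$ and $\|X_w\|=\|\nabla_wX\|=\|[u_w,X]\|$. Also, $\sum_wX_w$ equals $X$ minus its second copy. Therefore
$$\omega(XF)-\omega(X)\omega(F)=\tfrac12\sum_w\hat\omega(X_w\nabla_wF),$$
and so
$$|\omega(XF)-\omega(X)\omega(F)|\le\tfrac12\sum_w\|\nabla_wX\|\,\|\nabla_wF\|. \tag{6.1}$$

**Lemma 5.** Let $b_1,\dots,b_n$ be components of the cavity field at $x$, at times in $[0,\tau]$. Let $Y$ be an odd evolved operator at $y\ne x$ in the cavity system. Then, with constants independent of $n$,
$$\omega(b_1\cdots b_lYb_{l+1}\cdots b_n)=\sum_j\pm\,\omega(\text{pair}_j)\,\omega\Big(\prod_{i\ne j}b_i\Big)+O(n^2\varepsilon E_{xy}).$$
Here $\text{pair}_j$ is $b_jY$ for $j\le l$ and $Yb_j$ otherwise. The sign is that of moving the pair to the front.

*Proof.* We work on $\Lambda\setminus\{x\}$. The second copy of $Y$ contributes nothing to the expectation, since $Y$ is odd. So the left side equals
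$$\tfrac12\sum_w\hat\omega\big(b_1\cdots Y_w\cdots b_n-(r_wb_1)\cdots Y_w\cdots(r_wb_n)\big). \tag{6.2}$$

The operator $(\prod_{v<w}r_v)Y$ is an evolved operator at $y$, and $\nabla_wX=-[u_w,X]u_w^*$ for every $X$. Lemma 1 therefore gives
$$\|Y_w\|\lesssim E_{yw},\quad\|\nabla_wb_j\|\lesssim E_{xw},\quad\|[O,Y_w]\|\lesssim\Theta_{vwy},\quad\|[O,\nabla_wb_j]\|\lesssim\Theta_{vwx}. \tag{6.3}$$
Here $O$ is an evolved operator at $v$, or a cavity field with $v=x$. We also use $\sum_wE_{pw}\Theta_{wqr}\lesssim\Theta_{pqr}$.

Telescope the difference in (6.2), so that the $j$-th term contains $\nabla_wb_j$. We make three changes.

First, replace every remaining $r_wb_i$ by $b_i$. Since $\|b_i\|\le1$, the total cost is
$$\lesssim n^2\sum_wE_{yw}E_{xw}^2=n^2\Theta_{xxy}.$$

Second, move $Y_w$ and $\nabla_wb_j$ to the front, keeping their relative order. By (6.3), the total cost is
$$\lesssim n^2\sum_w(\Theta_{xwy}E_{xw}+E_{yw}\Theta_{xwx})\lesssim n^2\Theta_{xxy}.$$
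We are left with $\sum_j\pm\hat\omega(Q_j\prod_{i\ne j}b_i)$. Here $Q_j=\frac12\sum_wY_w\nabla_wb_j$, with the two factors reversed if $j\le l$. The case $n=1$ of (6.2) shows that $\hat\omega(Q_j)=\omega(\text{pair}_j)$.

Third, factor the expectation by applying (6.1) to the product state $\hat\omega$. Denote the new swap differences by $\nabla'_v$. By (6.3),
$$\|\nabla'_vQ_j\|\lesssim\Theta_{vxy},\qquad\Big\|\nabla'_v\prod_{i\neq j}b_i\Big\|\lesssim nE_{xv}.$$
The total cost is again $\lesssim n^2\Theta_{xxy}$.

The bound (3.3) completes the proof. ∎

Take $Y=\gamma^0_{yc}(t)$ and sum over $y$ with weights $J_{xy}$. By induction on $n$, the moment $\omega(b_1\cdots b_n)$ differs from its Wick value by $O(n^3(n-1)!!\,\varepsilon)$. Let $\Delta^d_x$ be the hybridization of the nonequilibrium bath
$$\Gamma(t,s)=\omega\big(b_x^0(t)b_x^0(s)^{\mathsf T}\big).$$

In a product of $m$ evolved observables at $x$, expand every $W$ and $W^*$ in (3.2). Each term of order $n$ is an on-site expectation times a cavity moment, and these terms have total weight at most $(Cm\tau)^n/n!$. The Wick errors are summable against this weight. Hence:

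> (∗) Correlations at $x$ agree, up to $O_m(\varepsilon)$, with those of the impurity model with hybridization $\Delta^d_x$.

Use the same expansion for two impurity models, replacing one Wick pair at a time. For bounded hybridizations and times at most $t$, this gives
$$\big|\langle A_1(t_1)\cdots A_m(t_m)\rangle_\Delta-\langle A_1(t_1)\cdots A_m(t_m)\rangle_{\Delta'}\big|\lesssim_m\int_0^t\|\Delta-\Delta'\|_s\,ds. \tag{6.4}$$

### 6.2 Closing the equations

Let $G^S_{xy}$ be the contour Green function of the lattice with $S$ removed. Hypothesis 1 of Lemma 2 follows from (6.1) and Lemma 1. Hypothesis 3 follows from (5.3).

For hypothesis 2, take the cavity at $x\neq y$ and contour times $t,s$. Then
$$G^S_{xy}(t,s)=-i\sum_n\frac{(-i)^n}{n!}\int\omega\big(\mathcal T\,V(u_1)\cdots V(u_n)\,\gamma_x^0(t)\gamma_y^0(s)^{\mathsf T}\big)\,du_1\cdots du_n.$$
By Lemma 5, up to a total error $O(\varepsilon E_{xy})$, the field $\gamma_y^0(s)$ contracts with the cavity field in exactly one factor $V(u)$.

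This factor is even, so it can be placed next to $\gamma_y^0(s)$ without a sign. The contraction then replaces $-iV(u)\gamma_y^0(s)^{\mathsf T}$ by
$$\gamma_x^0(u)^{\mathsf T}\sum_vT_{xv}G^{S\cup\{x\}}_{vy}(u,s).$$
The $n$ choices of this factor turn $1/n!$ into $1/(n-1)!$. The remaining series is exactly that of $G^S_{xx}(t,u)$. This is hypothesis 2.

Write $G[\Delta]$ and $Z[\Delta]$ for the impurity kernels. Lemma 2, (∗) and (4.2) give
$$\Delta^d_x=\mathcal L_x\big[G[\Delta^d]\big]+O(\varepsilon),\qquad G^d_{xy}=\mathcal P_{xy}\big[G[\Delta^d]\big]+O(\varepsilon E_{xy}). \tag{6.5}$$
By Lemma 3, $\Delta^d_x=\mathcal B_x[Z[\Delta^d]]+O(\varepsilon)$. By symmetry, these one-site kernels depend only on the sublattice $p$ of $x$.

Let $M^d_p=(T\mathcal GT)_{xx}$. This is the series $M_p$ in (2.5), with $(2k-1)!!$ replaced by $(J^{2k})_{00}$. Counting the closed walks that use $k$ distinct directions gives
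$$(1-k^2/d)\,(2k-1)!!\le(J^{2k})_{00}\le(2k-1)!!.$$
So $M^d_p=M_p+O(1/d)$ by (4.1). Cutting at the last intermediate visit to $x$ gives $M^d_p=(1+M_p^dZ_p)\mathcal B_x$. Therefore
$$\Delta^d=\Phi(\Delta^d)+O(\varepsilon),\qquad\Phi(\Delta)_p:=(1+M_pZ_p)^{-1}M_p. \tag{6.6}$$

In the series $Z=G-G\Delta G+\cdots$, every $\Delta$ stands between two kernels. So (4.1) and (6.4) give, on bounded sets of baths,
$$\|\Phi(\Delta)-\Phi(\Delta')\|_t\lesssim\int_0^t\|\Delta-\Delta'\|_s\,ds,$$
where the norms are maximized over $p$.

By Gronwall's inequality, $\Phi$ has at most one fixed point. The $\Delta^d$ are uniformly bounded, so the same inequality and (6.6) give
$$\|\Delta^d-\Delta^{d'}\|\lesssim d^{-1/2}+d'^{-1/2}.$$
Uniform limits preserve continuity and positive semidefiniteness. Hence $\Delta^d$ converges to a pair of nonequilibrium baths $\Delta$. This pair solves (2.5), and $\|\Delta^d-\Delta\|\lesssim\varepsilon$.

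For observables at a single site, (2.6) now follows from (∗) and (6.4). In general, split the $A_j$ into even and odd parts and group the factors by site, using Lemma 1. Then factor the expectation over the sites, using (6.1). Each step costs $O_m(\varepsilon)$, because $(EE)_{xy}\lesssim\varepsilon$ for $x\ne y$. This proves (2.6).

Finally, by (4.2) and (6.4), both relations in (6.5) remain true with $\Delta$ in place of $\Delta^d$. Lemma 3 then gives
$$G^d_{xy}-\mathcal G_{xy}=O(\varepsilon E_{xy}).$$
Squaring and summing over $y$ proves (2.7). ∎
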